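\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\cE{{\mathcal E}}
\def\cK{{\mathcal K}}
\def\cU{{\mathcal U}}
\def\cA{{\mathcal A}}
\def\one{{\mathbf 1}}
\def\ls{\lesssim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rem}{Rem}

\begin{document}

\title[Euler Maclaurin for a random walk and a curved domain]
{Euler Maclaurin with remainder for a random walk and a curved domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula with remainder for the integral of a smooth function over a
smooth domain, taken against the law of an arbitrary sum of independent random
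vectors. If six principal curvatures of the boundary are nonzero at every
point, the remainder is at most a constant times the sum of the fourth
moments. This extends the optimal rate $1/N$ in the multidimensional central
limit theorem from quadrics to general curved boundaries, without Cram\'er's
condition.
\end{abstract}

\maketitle

\section{Introduction}

A sum over a fine lattice is close to an integral, and the Euler Maclaurin
formula says how close. For a smooth function $f$ on $[0,1]$ and a positive
integer $t$ it gives
$$\tfrac12f(0)+f(\tfrac1t)+\dots+f(\tfrac{t-1}t)+\tfrac12f(1)
 =t\int_0^1f(x)\,dx+O(t^{-1}).$$
Karshon, Sternberg, and Weitsman \cite{KSW} proved a formula with remainder
for every simple integral polytope $\Delta\subset\R^d$. Applied to $t\Delta$
(see also \cite{GS}), it begins
\begin{equation}\label{polytope}
{\sum_{m\in t\Delta\cap\Z^d}}'f(m/t)=t^d\int_\Delta f(x)\,dx+O(t^{d-2}),
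\end{equation}
where points interior to a face of codimension $k$ have weight $2^{-k}$. Thus
the relative error is the \emph{square} of the mesh, although the summand
jumps at the boundary. The reason is that the facets fit the lattice exactly.
We ask whether the same accuracy is possible when the boundary is curved and
the lattice is replaced by a measure with no prescribed arithmetic structure.

Our substitute for the lattice is a random walk. Let $X_1,\dots,X_N$ be
independent random vectors in $\R^d$, not necessarily identically distributed,
and assume that
\begin{equation}\label{walk}
\E X_j=0,\qquad \sum_j\E X_jX_j^{\top}=\mathrm{Id},\qquad
L:=\sum_j\E|X_j|^4<\infty .
\end{equation}
Put $S=\sum X_j$. For normalized copies $X_j=Y_j/\sqrt N$ of one vector $Y$ we
have $L=\E|Y|^4/N$. For the simple random walk, the law of $S$ is a smoothly
weighted lattice whose mesh is about $L^{1/2}$, and Euler Maclaurin summation
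is the classical way to study it \cite{BR}. In general the law may live on a
dense subgroup or on a fractal, but we still regard $L^{1/2}$ as its mesh.

Let $\varphi$ be the standard Gaussian density, and let
$$\psi=\varphi-\frac16\sum_j\E(X_j\cdot\nabla)^3\varphi$$
be the density with the first Edgeworth correction. For a domain $\Omega$ we
define the remainder by
\begin{equation}\label{formula}
\E\,(f\one_\Omega)(S)=\int_\Omega f(x)\psi(x)\,dx+\Rem(\Omega,f).
\end{equation}
The analogue of \eqref{polytope} is the estimate $\Rem(\Omega,f)=O(L)$. It
fails for a half-space, where the simple random walk gives a remainder of order
$L^{1/2}$.

Most earlier work concerns copies of one vector $Y$, with $f=1$. If $Y$
satisfies Cram\'er's condition, the estimate $O(1/N)$ is classical \cite{BR},
but this condition excludes every discrete distribution. Without it, Esseen
\cite{Es} proved $O(N^{-d/(d+1)})$ for balls centered at the origin. Matthes
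\cite{Mt} extended this bound to smooth convex bodies of positive curvature;
see also Yarnold \cite{Y}. Bentkus and G\"otze \cite{BG2} reached the optimal
order $1/N$ for quadrics when $d\ge9$, and G\"otze and Zaitsev \cite{GZ} did so
when $d\ge5$. The lattice point problem has a parallel history: see
\cite{BG1,Go} for ellipsoids, and \cite{Hl,Mu,Gu} for convex bodies, where
Guo's exponent is about $d-2+1/d$. The proofs of the optimal estimates use the
quadratic equation of the boundary throughout. For general summands and
general curved boundaries we know of no better exponent than that of Matthes.

We prove in Theorem \ref{main} that
$$|\Rem(\Omega,f)|\le C(\Omega,f)\sum_j\E|X_j|^4$$
\emph{for every walk satisfying \eqref{walk}, provided that $\partial\Omega$
is smooth and has at least six nonzero principal curvatures at each point}. The
curvatures may have either sign, and the other ones may vanish. The order $L$
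cannot be improved. Six cannot be replaced by three; our argument does not
reach four or five.

Here is where the number six comes from. Put $t=L^{-1/2}$, and magnify by $t$
so that the mesh is one. The boundary has to be resolved to within $1/t$, and
to this accuracy it is a quadric only on patches of size $H=t^{1/3}$. We need
to save a factor $t=H^3$ on an average patch. Square root cancellation in seven
variables, six along the boundary and one across it, saves a little more than
that. Some patches have no cancellation, and since the approximating quadric
changes from patch to patch, we must show that such patches are rare whatever
the walk may be.

The proof has two ingredients. Proposition \ref{weyl} bounds the contribution
of a patch by the height of an auxiliary random lattice in $\R^{2d}$.
Proposition \ref{mean} bounds the mean of this height as the patch moves along
the boundary. The first develops the symmetrization and discretization
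arguments of \cite{BG2,GZ}. The second uses the method of Eskin, Margulis, and
Mozes \cite{EMM}, with a weighted maximum of the kind used by Benoist and Quint
\cite{BQ}. Bounding theta sums by heights, and treating the middle rank last,
are ideas from \cite{Go,BGHM}. In those papers the lattices come from one
quadratic form and lie on an orbit of $\mathrm{SL}(2,\R)$. Here no such group
is available, and Lemma \ref{singular} takes its place.

Section \ref{sec:applications} contains applications to norms, to lattice sums
over domains that need not be convex, and to likelihood ratio tests.

We write $e(s)=e^{2\pi is}$ and $\hat G(\zeta)=\int G(x)e(-\zeta\cdot x)\,dx$.
We put $n=d-1$ and $x=(x',x_d)\in\R^n\times\R$. Constants implied by $\ls$,
$\asymp$, and $O(\cdot)$ never depend on the walk or on a scale parameter. The
letter $c$ denotes small positive constants.

\section{Random walks and lattices}\label{sec:walks}

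Put $t=L^{-1/2}$. Until further notice, $t$ exceeds a large constant depending
on $d$.

Let $\bar X_j=X_j\one_{|X_j|\le1}$ and $\bar S=\sum\bar X_j$. Then
$\Prob(S\ne\bar S)\le L$ and $|\E\bar X_j|\le\E|X_j|^2$. Fix $\theta\in\R^d$
with $|\theta|\le1$. (Nonzero $\theta$ will be used only to treat large dilates
of the domain.) Define measures $\mu$ and $\mu^0$ by
$$\int G\,d\mu=\E\,e^{\theta\cdot\bar S}G(t\bar S),\qquad
 \int G\,d\mu^0=\int e^{\theta\cdot x}G(tx)\psi(x)\,dx .$$
Our task is to estimate
$$\cE(G)=\int G\,d\mu-\int G\,d\mu^0 .$$

The covariance matrices $C_j$ of the $\bar X_j$ satisfy
$\sum C_j=\mathrm{Id}+O(L)$ and $\sum\|C_j\|^2\le L$ in the Hilbert--Schmidt
norm. Averaging over signs, we find a choice for which
$\|\sum\pm C_j\|^2\le L$. Hence the indices can be split into two sets
$J_1,J_2$ with $\sum_{j\in J_i}C_j\ge\frac13\mathrm{Id}$. Correspondingly
$\mu=\mu_1*\mu_2$. Both factors have bounded mass, because
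$\E e^{\theta\cdot\bar X_j}\le1+2\E|X_j|^2$.

\subsection*{Domination by lattices}

\begin{Lemma}\label{dominate}
There are a compact set $\cK$ of lattices in $\R^d$ and a constant $c>0$,
depending only on $d$, and random lattices $\Gamma_1,\Gamma_2\in\cK$, such that
$$|\hat\mu_i(\zeta)|^{1/2}\ls\E\exp\big(-ct^2\dist(\zeta,\Gamma_i)^2\big)
\qquad\text{for all }\zeta\in\R^d .$$
\end{Lemma}

\begin{proof}
Let $\tilde X_j$ be the difference of two independent copies of $t\bar X_j$,
and put
$$\Pi(dz)=t^{-2}\sum_{j\in J_i}|z|^2\,\Prob(\tilde X_j\in dz).$$
Write $z^\circ=z/|z|$. The mass of $\Pi$ is at most $2d$, and
$$\int z^\circ z^{\circ\top}d\Pi\ge\tfrac23\mathrm{Id},\qquad
 \int|z|^2d\Pi\le16t^2L=16 .$$
Therefore the restriction $\Pi'$ of $\Pi$ to $|z|\le7$ satisfies
$\int z^\circ z^{\circ\top}d\Pi'\ge\frac13\mathrm{Id}$, and
$$\int\det(z_1^\circ,\dots,z_d^\circ)^2\,d\Pi'(z_1)\cdots d\Pi'(z_d)
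 =d!\det\int z^\circ z^{\circ\top}d\Pi'\ge3^{-d}.$$
The integrand is at most one. So the set on which it exceeds a suitable
positive constant has mass bounded below. Let $(z_1,\dots,z_d)$ be distributed
according to the normalized restriction of the product measure to this set. The
law of each $z_k$ is at most a constant times $\Pi$.

Put $w_k=\lceil1/|z_k|\rceil z_k$. These vectors have lengths in $[1,7]$, and
their determinant is bounded away from zero. Hence
$$\Gamma_i=\{\zeta\mid\zeta\cdot w_k\in\Z\text{ for all }k\}$$
lies in a fixed compact set. If $\|s\|$ denotes the distance from $s$ to $\Z$,
then $\|\zeta\cdot w_k\|/|w_k|\le\|\zeta\cdot z_k\|/|z_k|$, and so
\begin{equation}\label{dist}
\E\dist(\zeta,\Gamma_i)^2\ls\E\sum_k\|\zeta\cdot w_k\|^2
\ls\int\frac{\|\zeta\cdot z\|^2}{|z|^2}\,d\Pi(z).
\end{equation}

Up to a bounded factor, $\mu_i$ is a convolution of probability measures
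$\nu_j$, $j\in J_i$, where $\nu_j$ is at least $e^{-2}$ times the law of
$t\bar X_j$. Thus
$$1-|\hat\nu_j(\zeta)|^2\ge e^{-4}\,\E(1-\cos2\pi\zeta\cdot\tilde X_j)
\ge8e^{-4}\,\E\|\zeta\cdot\tilde X_j\|^2 .$$
Using $s\le e^{s-1}$ and \eqref{dist}, we get
$|\hat\mu_i(\zeta)|^{1/2}\ls\exp(-ct^2\,\E\dist(\zeta,\Gamma_i)^2)$. Now apply
Jensen's inequality.
\end{proof}

We take $\Gamma_1$ and $\Gamma_2$ to be independent. Since
$|\hat\mu|\ls|\hat\mu_1|^{1/2}$, the lemma gives, for every $W\ge0$,
\begin{equation}\label{comb}
\int W|\hat\mu|\,d\zeta\ls t^{-d}\sup_{\Gamma\in\cK,\ \eta\in\R^d}\
\sum_{m\in\Gamma}W(m+\eta).
\end{equation}
Majorizing the indicator of a unit ball by a function whose Fourier transform
has compact support, we deduce that
\begin{equation}\label{ball}
\mu(B)\ls t^{-d}\quad\text{for every ball $B$ of radius one.}
\end{equation}
By the Cauchy--Schwarz inequality, $\sum\E|X_j|^3\le(dL)^{1/2}$. Hence
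$|\hat\mu^0(\zeta)|\ls e^{-t^2|\zeta|^2}$, so \eqref{comb} also holds for
$\mu^0$, and $\mu^0$ has density $O(t^{-d})$.

\subsection*{Low frequencies}

Fix $c_1>0$ such that no lattice in $\cK$ has a nonzero vector shorter than
$2c_1$. The next lemma is the usual Edgeworth computation.

\begin{Lemma}\label{edgeworth}
For $|\zeta|\le c_1$ we have
$|\hat\mu(\zeta)-\hat\mu^0(\zeta)|\ls t^{-2}e^{-ct^2|\zeta|^2}$.
\end{Lemma}

\begin{proof}
Put $\xi=t\zeta$. Each of the two terms is $O(e^{-c|\xi|^2})$, the first by
Lemma \ref{dominate}. This suffices if $|\xi|\ge t^{1/4}$. Otherwise put
$z=\theta-2\pi i\xi$. By Taylor's formula,
$$\E e^{z\cdot\bar X_j}-1=\tfrac12\E(z\cdot X_j)^2+\tfrac16\E(z\cdot X_j)^3
+O\big((1+|\xi|)^4\E|X_j|^4\big);$$
the error term also absorbs the effect of truncation on the first three
moments. The left hand side is $O((1+|\xi|)^2\E|X_j|^2)$, which is small, and
its square is absorbed in the same way. Taking logarithms and summing, we get
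$$\hat\mu(\zeta)=\exp\Big(\tfrac12z\cdot z+C(z)+O\big(L(1+|\xi|)^4\big)\Big),
\qquad C(z)=\tfrac16\sum_j\E(z\cdot X_j)^3 .$$
On the other hand $\hat\mu^0(\zeta)=e^{z\cdot z/2}(1+C(z))$. Since
$|C(z)|\ls L^{1/2}(1+|\xi|)^3\ls1$, the difference is
$O(L(1+|\xi|)^6e^{-2\pi^2|\xi|^2})$.
\end{proof}

Combining this with \eqref{comb}, we see that if $G$ is a Schwartz function and
$|\hat G(\zeta)|\ls|\zeta|^{-d-1}$ for $|\zeta|\ge c_1$, then
\begin{equation}\label{low}
|\cE(G)|\ls t^{-d}+t^{-2}\int|\hat G(\zeta)|e^{-ct^2|\zeta|^2}d\zeta .
\end{equation}

\subsection*{Weyl differencing for a random walk}

Let $\Lambda$ be a lattice in $\R^{2d}$. For a subgroup $M$, let $|M|$ be its
covolume in its real span, with $|\{0\}|=1$. Put
$$\alpha_i(\Lambda)=\max_{\operatorname{rank}M=i}|M|^{-1},\qquad
\alpha(\Lambda)=\max_{0\le i\le2d}\alpha_i(\Lambda).$$
We call $\alpha(\Lambda)$ the \emph{height} of $\Lambda$. It satisfies
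\begin{equation}\label{count}
\alpha(\Lambda)\asymp\#\{v\in\Lambda\mid|v|\le1\}
\asymp\sum_{v\in\Lambda}e^{-2\pi|v|}.
\end{equation}
Indeed, no ball of radius $\frac12$ contains more points of $\Lambda$ than the
unit ball about the origin. This gives the second relation. For every $M$, some
ball of radius $\frac12$ contains $\gtrsim|M|^{-1}$ points of $M$, by
averaging. Conversely, the vectors of length at most one generate a subgroup
$M$ with a fundamental domain of bounded diameter, so their number is
$\ls|M|^{-1}$.

For a Schwartz function $F$ on $\R^d$, put
$$\cA_F(y,\zeta)=\int F(x+y)\overline{F(x)}\,e(-\zeta\cdot x)\,dx .$$

\begin{Proposition}\label{weyl}
Let $g$ be a linear map of $\R^{2d}$ with $|\det g|=1$ and
$\|g^{\pm1}\|\ls t$. If $|\cA_F(y,\zeta)|\le(1+|g(y,\zeta)|)^{-2d-1}$ for all
$y,\zeta$, then
$$\Big|\int F\,d\mu\Big|\ls
t^{-d}\,\E\Big[\alpha\big(g(\Gamma_2^*\oplus\Gamma_1)\big)^{1/2}\Big],$$
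where the star denotes the dual lattice.
\end{Proposition}

It will be essential that the square root is inside the expectation, and that
the laws of the $\Gamma_i$ do not depend on $F$ or $g$.

\begin{proof}
Suppose that $W\ge0$ and $W(\zeta+\eta)\ls(1+t|\eta|)^{2d+1}W(\zeta)$. By Lemma
\ref{dominate} and Minkowski's inequality in $L^2(W\,d\zeta)$,
\begin{equation}\label{minkowski}
\begin{aligned}
\Big(\int W|\hat\mu_i|\,d\zeta\Big)^{1/2}
&\ls\E\Big[\Big(\sum_{m\in\Gamma_i}\int W(m+\eta)e^{-2ct^2|\eta|^2}d\eta
\Big)^{1/2}\Big]\\
&\ls t^{-d/2}\,\E\Big[\Big(\sum_{m\in\Gamma_i}W(m)\Big)^{1/2}\Big].
\end{aligned}
\end{equation}
We will use this twice. Let $P(v)=(1+|v|^2)^{-(2d+1)/2}$ on $\R^{2d}$. Its
Fourier transform is a positive multiple of $e^{-2\pi|v|}$, so
$0<\hat P\ls P$. Let $\tilde\mu$ be the image of $\mu_2\times\mu_2$ under
subtraction. By the Cauchy--Schwarz inequality and Fourier inversion,
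\begin{align*}
\Big|\int F\,d\mu\Big|^2
&\ls\iiint F(x+y_1)\overline{F(x+y_2)}\,d\mu_1(x)\,d\mu_2(y_1)\,d\mu_2(y_2)\\
&\le\iint|\cA_F(y,\zeta)|\,|\hat\mu_1(\zeta)|\,d\tilde\mu(y)\,d\zeta .
\end{align*}
Apply \eqref{minkowski} with $W(\zeta)=\int P(g(y,\zeta))\,d\tilde\mu(y)$. The
result is
$$\Big|\int F\,d\mu\Big|\ls t^{-d/2}\,
\E\Big[\Big(\int\sum_{m\in\Gamma_1}P(g(y,m))\,d\tilde\mu(y)\Big)^{1/2}\Big].$$
Fix $\Gamma_1$, and let $g^*$ be the inverse transpose of $g$. By Fourier
inversion in $y$ and Poisson summation in $m$, the inner integral equals
$$|\Gamma_1|^{-1}\int\sum_{l\in\Gamma_1^*}\hat P(g^*(\zeta,l))\,
|\hat\mu_2(\zeta)|^2d\zeta
\ls\int\sum_{l\in\Gamma_1^*}P(g^*(\zeta,l))\,|\hat\mu_2(\zeta)|\,d\zeta .$$
A second application of \eqref{minkowski} gives another factor $t^{-d/2}$ and
leaves, under the square root, the sum of $P$ over
$g^*(\Gamma_2\oplus\Gamma_1^*)$. By Poisson summation, this sum is comparable
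to the sum of $\hat P$ over $g(\Gamma_2^*\oplus\Gamma_1)$. We conclude by
\eqref{count}.
\end{proof}

\section{Lattices associated to a curved hypersurface}\label{sec:mean}

Let $U\subset\R^n$ be an open ball, and write $sU$ for the concentric ball
with $s$ times the radius. Let $\gamma$ be a smooth real function near
$\overline U$. Denote its Hessian by $A$, and the upper left $6\times6$ block
of $A$ by $A'$. We assume that there are a matrix $A_0'$ and a constant $c_0>0$
such that
\begin{equation}\label{rank}
|A_0'p|\ge2c_0|p|\quad(p\in\R^6),\qquad \|A'(x)-A_0'\|\le c_0\quad(x\in U).
\end{equation}
From now on constants may depend on $U$, on $c_0$, and on bounds for finitely
many derivatives of $\gamma$.

For $u=(u',u_d)$ put $\Phi(u)=u_d\gamma(u')$. The Hessian of $\Phi$ is
$$Z(u)=\begin{pmatrix}u_dA(u')&\nabla\gamma(u')\\
\nabla\gamma(u')^\top&0\end{pmatrix}.$$
We let $u$ range over $\cU=U\times\{\frac18<|u_d|<4\}$ and over its subset
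$\cU_0=\frac34U\times\{\frac14<|u_d|<3\}$. For $H>0$ and a symmetric matrix
$Y$, define symplectic maps of $\R^d\times\R^d$ by
$$D_H(p,q)=(p/H,Hq),\qquad n_Y(p,q)=(p,q+Yp).$$

\begin{Proposition}[Mean value of the height]\label{mean}
For every lattice $\Lambda\subset\R^{2d}$ and all $T,H\ge1$,
$$\int_{\cU_0}\alpha(D_Hn_{TZ(u)}\Lambda)^{1/2}du\ls
H^{d/2-3}\sup_{u\in\cU}\alpha(n_{TZ(u)}\Lambda)^{1/2}.$$
\end{Proposition}

We first follow a single subgroup of $\Lambda$, and then all subgroups at once.

\subsection*{One subgroup}

Cover $\cU_0$ by the cubes that meet it in a grid of side $\kappa/T$. These are
the cubes of \emph{level} $0$. Subdividing repeatedly, we get cubes of level
$j$, of side $\kappa\rho$, where $\rho=4^{-j}/T\le1$. We fix $\kappa\le1$ so
small that all the cubes lie in $\cU$, and that for $u,u_0$ in one cube of
level $j$,
\begin{equation}\label{small}
Y(u):=\rho^{-1}(Z(u)-Z(u_0))\ \text{ has norm}\le\tfrac14,\qquad
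\|A(u')-A(u_0')\|\le\tfrac14c_0 .
\end{equation}
For a subgroup $M$ of $\Lambda$, put $|M|_{j,u}=|D_{2^j}n_{TZ(u)}M|$. With
$\tau=2^l$ we have
\begin{equation}\label{cocycle}
D_{2^{j+l}}n_{TZ(u)}=D_\tau n_{Y(u)}\,D_{2^j}n_{TZ(u_0)} .
\end{equation}
In particular, $|M|_{j,u}$ changes by a bounded factor when $u$ moves within a
cube of level $j$, or when $j$ changes by one.

The \emph{slice} of the cube through $u_0$ consists of its points of the form
$u=u_0+\rho(\xi,0,\nu)$, with $\xi\in\R^6$ and $\nu\in\R$. Thus $(\xi,\nu)$
ranges over a cube of side $\kappa$ that contains the origin. Put
$\ell_u(p,q)=q+Y(u)p$.

\begin{Lemma}\label{singular}
Let $V$ be a subspace of $\R^{2d}$ on which $p_m=0$ for $7\le m\le n$, and let
$s_1(u)\ge s_2(u)\ge\dots$ be the singular values of $\ell_u$ on $V$. If
$\dim V\ge2k-1$ and $\tau\ge1$, then the integral over the slice satisfies
$$\iint\prod_m(1+\tau^2s_m(u))^{-1/2}\,d\xi\,d\nu\ls
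\begin{cases}\tau^{-1}&k=1,\\ \tau^{-2}&k=2,\\ \tau^{-3}\log2\tau&k=3,\\
\tau^{-3}&k=4,\end{cases}$$
uniformly in $V$.
\end{Lemma}

\begin{proof}
Let $k'=\min(k,3)$. If $s_{k'}(u_0)\ge\frac12$, then $s_{k'}(u)\ge\frac14$
everywhere by \eqref{small}, and the integrand is $O(\tau^{-k'})$. So we may
assume that the map $(p,q)\mapsto q$ on $V$ has at most $k'-1\le2$ singular
values that are $\ge\frac12$.

For $(p,q)\in V$ we have $p'\in\R^6\subset\R^n$, and
\begin{equation}\label{ell}
\ell_u(p,q)=q+\big(B(\xi)p'+\nu A(u')p'+p_d\beta(\xi),\ \beta(\xi)\cdot p'\big),
\end{equation}
where $B(\xi)$ is a bounded matrix and
$\beta(\xi)=\rho^{-1}(\nabla\gamma(u')-\nabla\gamma(u_0'))$ is a bounded
vector. The derivative of $\beta$ is the restriction of $A(u')$ to $\R^6$.

We will use the following observation. Let $h$ be a $C^1$ map on the
$\xi$-cube. Suppose that $|Dh(0)\xi|\ge\frac12c_0|\xi|$ on a subspace of
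dimension $m$, and that $\|Dh-Dh(0)\|\le\frac14c_0$. Then the set
$\{|h|\le s\}$ meets each translate of the subspace in a set of diameter
$O(s)$, so its measure is $O(s^m)$.

\emph{Step 1.} Let $w(\xi)\in\R^{2d}$ be the vector with $p=(0,\dots,0,1)$ and
$q=(-\beta(\xi),0)$, and put $\delta(\xi)=\dist(w(\xi),V)$. The adjoint of the
map $(p,q)\mapsto q$ on $V$ sends $q$ to the orthogonal projection of $(0,q)$
on $V$. Hence $\dist((0,q),V)\ge\frac12|q|$ for all $q$ in a subspace of
codimension two. By \eqref{rank} and \eqref{small}, the observation applies
with $m=4$ to the projection of $w(\xi)$ on $V^\perp$. Therefore
\begin{equation}\label{delta}
\int\delta(\xi)^{-3}d\xi\ls1 .
\end{equation}

\emph{Step 2.} Fix $\xi$, and suppose that $s_k\le s$ at both $\nu_1$ and
$\nu_2$. At each of these points, $\ell_u$ has norm at most $s$ on a subspace
of $V$ of codimension $k-1$. Since $\dim V\ge2k-1$, the two subspaces share a
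unit vector $v=(p,q)$. From \eqref{ell} and \eqref{rank} we get
$$|\nu_1-\nu_2|\,|p'|\ls s,\qquad |v-p_dw|\ls s+|p'| .$$
Moreover $|p_d|\delta\le|v-p_dw|$ and $\delta\le|w|\ls1$. Multiplying the
inequality $1\le|v-p_dw|+|p_d||w|$ by $\delta$, we find that
$\delta\ls|v-p_dw|$. It follows that $|\nu_1-\nu_2|\,\delta\ls s$.

Thus $\{\nu\mid s_k\le s\}$ has measure $O(s/\delta(\xi))$. Since $s_k\le2$,
summation over dyadic values of $s$ gives
\begin{equation}\label{radial}
\int(1+\tau^2s_k)^{-m/2}d\nu\ls\frac1{\delta(\xi)}\cdot
\begin{cases}\tau^{-1}&m=1,\\ \tau^{-2}\log2\tau&m=2,\\ \tau^{-2}&m=3.
\end{cases}
\end{equation}
Together with \eqref{delta}, this settles the case $k=1$.

\emph{Step 3.} Let $k\ge2$. There is a subspace of $V$ of dimension at least
$2k-k'\ge2$ on which $|q|\le\frac12|(p,q)|$. It contains a unit vector with
$p_d=0$, and this vector has $|p'|\ge\frac12$. The last component of
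\eqref{ell} shows that
$$s_1(u)\ge\sigma(\xi):=|q_d+\beta(\xi)\cdot p'| .$$
This lower bound does not depend on $\nu$. The gradient of $\beta(\xi)\cdot p'$
is $A'(u')p'$, so the observation with $m=1$ gives
$\int\sigma^{-3/4}d\xi\ls1$. The integrand of the lemma is at most
$$\tau^{-1}\sigma(\xi)^{-1/2}(1+\tau^2s_k)^{-(k-1)/2}.$$
We integrate in $\nu$ by \eqref{radial}. Finally,
$\int\sigma^{-1/2}\delta^{-1}d\xi\ls1$ by \eqref{delta} and H\"older's
inequality with exponents $\frac32$ and $3$.
\end{proof}

Put
$$\lambda=\frac d2-3,\qquad\lambda_i=\lambda-\frac{|d-i|}{14}
\quad(0\le i\le2d).$$

\begin{Lemma}\label{single}
Let $Q$ be a cube of level $j$, let $u_0\in Q$, and let $M$ have rank $i$. For
every $l\ge0$,
$$\frac1{\operatorname{vol}Q}\int_Q|M|_{j+l,u}^{-1/2}\,du\ls
2^{l\lambda_i}\,|M|_{j,u_0}^{-1/2}.$$
\end{Lemma}

\begin{proof}
It is enough to bound the average over each slice, and we may move $u_0$ into
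that slice. Let $\tau=2^l$. For a subspace $V$ of dimension $i$, let $J_V(u)$
be the factor by which $D_\tau n_{Y(u)}$ multiplies volumes in $V$. By
\eqref{cocycle}, it suffices to show that the average of $J_V^{-1/2}$ is
$O(\tau^{\lambda_i})$ for every $V$.

A map of determinant one distorts volumes in $V$ as its inverse transpose does
in $V^\perp$. For a symplectic map, the inverse transpose is its conjugate by
the isometry $(p,q)\mapsto(-q,p)$. We may therefore assume that $i=d-a$ with
$a\ge0$.

For $v=(p,q)$ we have
$$|D_\tau n_{Y(u)}v|^2=\tau^{-2}|p|^2+\tau^2|\ell_uv|^2
\gtrsim\tau^{-2}\big(|v|^2+\tau^4|\ell_uv|^2\big).$$
Hence $J_V^{-1/2}\ls\tau^{i/2}\prod_m(1+\tau^2s_m)^{-1/2}$, where the $s_m$ are
the singular values of $\ell_u$ on $V$. Singular values can only decrease on
passing to a subspace. We pass to the subspace on which $p_m=0$ for
$7\le m\le n$; its dimension is at least $7-a$.

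We need the average of the product to be $O(\tau^{-3+3a/7})$. This is trivial
for $a\ge7$. Otherwise it follows from Lemma \ref{singular}, with $k=4$ for
$a=0$, with $k=3$ for $a=1,2$, with $k=2$ for $a=3,4$, and with $k=1$ for
$a=5,6$.
\end{proof}

\subsection*{All subgroups}

A subgroup is \emph{primitive} if it is the intersection of $\Lambda$ with a
subspace. A subgroup of least covolume in its rank is primitive. For primitive
subgroups of any lattice one has
\begin{equation}\label{submodular}
|M\cap M'|\,|M+M'|\le|M|\,|M'| ;
\end{equation}
see \cite[Lemma 5.6]{EMM}. If $M\ne M'$ both have rank $i$, the groups on the
left have ranks $i-k$ and $i+k$ for some $k\ge1$.

\begin{proof}[Proof of Proposition \ref{mean}]
Write $\alpha_i(j,u)=\alpha_i(D_{2^j}n_{TZ(u)}\Lambda)$, and let $I_0$ be the
supremum in the statement. Integrals are over the union of the cubes of level
$0$. We may assume that $H=2^J$. The proof has two steps: we first save a power
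of $H$ in every rank other than $d$, and then use this saving in rank $d$.

\emph{Step 1.} Let $l\ge1$ and $0<\varepsilon<1$, to be chosen below. For $M$
of rank $i$ put
$$W_{j,u}(M)=\varepsilon^{i(2d-i)}\,4^{-j\lambda_i}\,|M|_{j,u}^{-1},\qquad
m_j(u)=\max_MW_{j,u}(M).$$
Since $\lambda_i$ is concave in $i$, \eqref{submodular} implies
\begin{equation}\label{isolated}
W_{j,u}(M)\,W_{j,u}(M')\le\varepsilon^2m_j(u)^2
\end{equation}
for distinct primitive subgroups of equal rank.

Let $Q$ be a cube of level $j$ with center $u_0$, and let $M_i$ minimize
$|M|_{j,u_0}$ in rank $i$. By \eqref{cocycle}, for $u\in Q$ all the ratios
$W_{j+l,u}(M)/W_{j,u_0}(M)$ lie between $1/X$ and $X$, where $X$ depends only
on $l$ and $d$. Take $\varepsilon=1/(2X^2)$. Suppose that $M$, of rank $i$,
attains $m_{j+l}(u)$. Then
$$W_{j,u_0}(M_i)\ge W_{j,u_0}(M)\ge X^{-1}m_{j+l}(u)\ge X^{-2}m_j(u_0),$$
and \eqref{isolated} forces $M=M_i$. Consequently
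$m_{j+l}(u)^{1/2}\le\sum_iW_{j+l,u}(M_i)^{1/2}$ on $Q$. Applying Lemma
\ref{single} and summing over the cubes, we get
$$\int m_{j+l}^{1/2}\,du\le C\int m_j^{1/2}\,du,$$
where $C$ does not depend on $l$ or $\varepsilon$. Now fix $l$ so that
$C\le2^{l/28}$. Iteration gives $\int m_j^{1/2}du\ls2^{j/28}I_0$ for all $j$.
Hence
\begin{equation}\label{others}
\int\alpha_i(j,u)^{1/2}du\ls2^{j(\lambda-1/28)}I_0\qquad\text{for }i\ne d .
\end{equation}

\emph{Step 2.} For each cube $Q$ of level $j$, choose a subgroup $M_Q$ of rank
$d$ that minimizes $|M|_{j,u}$ at the center of $Q$. Then
$|M_Q|_{j,u}^{-1}\asymp\alpha_d(j,u)$ throughout $Q$. If $j\ge1$, the subgroup
chosen for the parent of $Q$ has the same property. Call $Q$ \emph{new} if
$j=0$ or if these two subgroups differ. By \eqref{submodular}, on a new cube of
level $j\ge1$,
\begin{equation}\label{new}
\alpha_d(j,u)\ls\max_{i\ne d}\alpha_i(j,u).
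\end{equation}
Every cube of level $J$ has the same subgroup as the smallest new cube that
contains it. So, by Lemma \ref{single}, \eqref{new}, and \eqref{others},
\begin{align*}
\int\alpha_d(J,u)^{1/2}du
&\ls\sum_{j=0}^J\ \sum_{Q\text{ new, of level }j}\int_Q|M_Q|_{J,u}^{-1/2}du\\
&\ls\sum_{j=0}^J2^{(J-j)\lambda}\sum_{Q\text{ new, of level }j}
\int_Q\alpha_d(j,u)^{1/2}du\\
&\ls2^{J\lambda}I_0\sum_{j\ge0}2^{-j/28}.
\end{align*}
This and \eqref{others} prove the proposition.
\end{proof}

\section{The remainder for a smoothed boundary}\label{sec:smoothed}

We keep $U$ and $\gamma$ as in Section \ref{sec:mean}. By a \emph{symbol} we
mean a smooth function $b(x',k)$ on $\R^n\times\R$ that vanishes unless
$x'\in\frac12U$ and satisfies
$$|\partial_{x'}^a\partial_k^mb(x',k)|\le C_{a,m}(1+|k|)^{-1-m}$$
for all $a$ and $m$. When $b$ has compact support, put
$$I_b(x)=\int b(x',k)\,e\big(k(x_d-\gamma(x'))\big)\,dk .$$

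\begin{Proposition}\label{smoothed}
Let $1\le R\le t^2$, and let $b$ be a symbol that vanishes for $|k|\ge R^2$.
Let $x_0\in\R^d$ and $G(x)=I_b(x/R-x_0)$. Then
$$|\cE(G)|\ls(R/t)^d\,(R^{-2}+t^{-2}).$$
The constant is independent of $x_0$ and involves only finitely many of the
$C_{a,m}$.
\end{Proposition}

\begin{proof}
We will estimate the pieces of $G$ only through absolute values of Fourier
transforms and of the functions $\cA_F$. These are unchanged by translation, so
we take $x_0=0$.

Let $\chi_0$ be smooth, equal to one on $[-1,1]$, and supported in $[-2,2]$.
Put $\chi(s)=\chi_0(s)-\chi_0(2s)$. Let $c_2\in(0,1)$ be a small constant. Let
$K$ run over $R,R/2,R/4,\dots$, and let $K_*$ be the value that lies in
$(c_2/2,c_2]$. The decomposition
$$b=b\,\chi_0\Big(\frac k{RK_*}\Big)+\sum_{K>K_*}b\,\chi\Big(\frac k{RK}\Big)$$
gives $G=G_*+\sum G_K$.

The transform $\hat G_*$ is $O(R^d)$ and is supported in $|\zeta_d|\le2c_2$. It
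is $R^d$ times an integral over $x\in U$ with phase
$-R(\zeta_d\gamma(x)+\zeta'\cdot x)$. If $c_2$ is small and $|\zeta|\ge c_1$,
the gradient of this phase has length $\gtrsim R|\zeta|$, and integration by
parts gives $|\hat G_*(\zeta)|\ls|\zeta|^{-d-1}$. By \eqref{low},
$|\cE(G_*)|\ls t^{-d}+R^dt^{-d-2}$, which is acceptable.

For the other pieces put $T=R/K$ and $b_K(u)=RK\,b(u',RKu_d)\chi(u_d)$. The
derivatives of $b_K$ are bounded independently of $R$ and $K$. We have
\begin{equation}\label{GK}
G_K(x)=K^{-1}\int b_K(w/K)\,e\big(-RK\Phi(w/K)\big)\,e(w_dx_d)\,dw_d,
\qquad w'=x'/T,
\end{equation}
and
\begin{equation}\label{GKhat}
\hat G_K(\zeta)=K^{-1}R^n\int_Ub_K(x,\zeta_d/K)\,
e\big(-R(\zeta_d\gamma(x)+\zeta'\cdot x)\big)\,dx .
\end{equation}
In particular $\hat G_K$ is $O(R^d)$ and is supported in
$K/2\le|\zeta_d|\le2K$. The Gaussian decay of $\hat\mu^0$ then shows that
$\sum_K|\int G_K\,d\mu^0|\ls R^dt^{-d-2}$. Since $T$ runs over powers of two,
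it remains to prove that
\begin{equation}\label{goal}
\Big|\int G_K\,d\mu\Big|\ls t^{-d}R^{d-2}\,T^{-1}.
\end{equation}

\emph{The case $K\le R^{1/2}$.} Insert in \eqref{GKhat} a smooth partition of
unity at a small multiple of the scale $(RK)^{-1/2}$. At this scale the phase
is affine up to a function with bounded derivatives. With
$v(x)=\zeta'+\zeta_d\nabla\gamma(x)$, we obtain
$$|\hat G_K(\zeta)|\ls K^{-1}R^n\int_U\big(1+T^{1/2}|v(x)|\big)^{-n-8}dx .$$
Cut $U$ into $O(K^n)$ pieces by a grid of side $1/K$. On a piece that contains
the point $x_1$ we have $v(x)=v(x_1)+O(1)$. If $x$ and $\tilde x$ differ only
in their first six coordinates, then $|v(x)-v(\tilde x)|\gtrsim K|x-\tilde x|$
by \eqref{rank}. So the integral over the piece is
$$\ls K^{-(n-6)}\,(T^{1/2}K)^{-6}\,
\big(1+|\zeta'+\zeta_d\nabla\gamma(x_1)|\big)^{-n-1}.$$
The sum of the last factor over the points with $|\zeta_d|\le2K$ in any
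translate of a lattice in $\cK$ is $O(K)$. By \eqref{comb},
$|\int G_K\,d\mu|\ls t^{-d}R^nT^{-3}$. This implies \eqref{goal}, because
$T^2\ge R$.

\emph{The case $K>R^{1/2}$.} Define $H\ge1$ by $H^3=K^2/R=R/T^2$. Let $\omega$
be a smooth function on $\R^d$ with integral one, supported in a small ball
about the origin. Put
\begin{align*}
B_u(w)&=\omega\Big(\frac{w-Ku}H\Big)\,b_K(w/K)\,e\big(-RK\Phi(w/K)\big),\\
F_u(x)&=\int B_u(x'/T,w_d)\,e(w_dx_d)\,dw_d .
\end{align*}
Since $H\le K$, these functions vanish unless $u\in\cU_0$. By \eqref{GK},
\begin{equation}\label{packets}
G_K=K^{-1}(K/H)^d\int_{\cU_0}F_u\,du .
\end{equation}

Expand $\Phi$ to second order at $u$. Because $RK(H/K)^3=1$, the Taylor
remainder can be absorbed in the amplitude:
$$B_u(w)=\Psi_u\Big(\frac{w-Ku}H\Big)\,
e\Big(-\frac T2\,w\cdot Z(u)w+\text{an affine function of }w\Big),$$
where $\Psi_u$ is supported in the unit ball and has uniformly bounded
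derivatives. Hence
$$|\cA_{B_u}(p,q)|\ls H^d\big(1+|p|/H+H|q+TZ(u)p|\big)^{-2d-1}.$$
Plancherel's formula in the last variable gives
$|\cA_{F_u}(y,\zeta)|=T^n|\cA_{B_u}(p,q)|$, where
$$(p,q)=E_T(y,\zeta):=\big((y'/T,\ \zeta_d),\ (T\zeta',\,-y_d)\big).$$
The map $g=D_Hn_{TZ(u)}E_T$ has determinant $\pm1$, and
$$\|g^{\pm1}\|\ls TH=(RT)^{1/3}\le R^{1/2}\le t .$$
So Proposition \ref{weyl} applies. With
$\Lambda=E_T(\Gamma_2^*\oplus\Gamma_1)$, it gives
\begin{equation}\label{packet}
\Big|\int F_u\,d\mu\Big|\ls t^{-d}\,T^{n/2}H^{d/2}\,
\E\big[\alpha(D_Hn_{TZ(u)}\Lambda)^{1/2}\big].
\end{equation}

We next bound the supremum in Proposition \ref{mean}. Let $u\in\cU$. If the
vector $n_{TZ(u)}E_T(y,\zeta)$ lies in the unit ball, then
$$|y'|\le T,\quad|\zeta_d|\le1,\quad
|T\zeta'+T\zeta_d\nabla\gamma+u_dAy'|\le1,\quad
|y_d-\nabla\gamma\cdot y'|\le1,$$
with $A$ and $\nabla\gamma$ evaluated at $u'$. The first three inequalities
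force $|\zeta|\ls1$, so there are $O(1)$ choices of $\zeta\in\Gamma_1$. Given
$\zeta$, the last two inequalities and \eqref{rank} determine $y_1,\dots,y_6$
and $y_d$, up to $O(1)$, as affine functions of the other $n-6$ coordinates
with bounded slopes. This leaves $O(T^{n-6})$ choices of $y\in\Gamma_2^*$. By
\eqref{count},
$$\alpha(n_{TZ(u)}\Lambda)\ls T^{n-6}.$$

Now insert \eqref{packet} in \eqref{packets}, interchange the expectation with
the integral over $u$, and apply Proposition \ref{mean} to each value of
$\Lambda$. We get
\begin{align*}
\Big|\int G_K\,d\mu\Big|
&\ls K^nH^{-d}\cdot t^{-d}T^{n/2}H^{d/2}\cdot H^{d/2-3}T^{(n-6)/2}\\
&=t^{-d}R^nT^{-3}H^{-3}=t^{-d}R^{d-2}T^{-1},
\end{align*}
which is \eqref{goal}.
\end{proof}

\section{Euler Maclaurin formula with remainder for curved domains}
\label{sec:main}

Let $\Omega\subset\R^d$ be a closed domain with smooth boundary, and let $x_*$
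be a boundary point at which six principal curvatures are nonzero. The
hypotheses \eqref{walk} are invariant under rotations. We may therefore assume
that near $x_*$ the domain is given by $x_d\le\gamma(x')$, where $\gamma$
satisfies \eqref{rank} on a ball $U$ centered at $x_*'$. Let $f$ be smooth and
supported in a small neighborhood of $x_*$ on which $x'\in\frac14U$. Put
$F=f\one_\Omega$. We claim that
\begin{equation}\label{local}
|\cE(F(\cdot/R))|\ls(1+R/t)^d\,t^{-2}\,\|f\|_{C^m}\qquad\text{for all }R>0,
\end{equation}
where $m$ depends only on $d$. All our estimates use a bounded number of
derivatives of $f$, so we normalize $\|f\|_{C^m}=1$.

For $R\le1$ the claim follows from \eqref{ball} and the bound on the density of
$\mu^0$. For $R\ge t^2$ it holds because $\mu$ and $\mu^0$ have bounded total
variation. So let $1\le R\le t^2$, and write $s=x_d-\gamma(x')$.

We first bound the mass near the boundary. Choose a smooth function
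$h\ge\one_{U/4}$ supported in $\frac12U$, and a Schwartz function
$\phi\ge\one_{[-1,1]}$ with $\hat\phi$ supported in $[-1,1]$. Then
$b=h(x')R^{-2}\hat\phi(k/R^2)$ is a symbol, uniformly in $R$, and
$I_b=h(x')\phi(R^2s)$. The integral of any translate of $I_b(\cdot/R)$ against
$|\mu^0|$ is $O(t^{-d}R^{d-2})$. So Proposition \ref{smoothed} shows that for
every $s_0\in\R$,
\begin{equation}\label{layer}
(\mu+|\mu^0|)\big\{Rx\ \big|\ x'\in\tfrac14U,\ |s-s_0|\le R^{-2}\big\}
\ls(R/t)^d(R^{-2}+t^{-2}).
\end{equation}

Next take
$$b(x',k)=\chi_0(2k/R^2)\int_{-\infty}^0f(x',\gamma(x')+s)\,e(-ks)\,ds .$$
Integration by parts shows that this too is a symbol, uniformly in $R$. The
function $I_b$ is the convolution of $F$, in the last variable, with a Schwartz
kernel of integral one and width $R^{-2}$. As a function of $s$, the function
$F$ has bounded support and is Lipschitz except for a bounded jump at zero.
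Hence, for a fixed ball $B$,
$$|F(x)-I_b(x)|\ls R^{-2}\one_B(x)+\one_{U/4}(x')\,(1+R^2|s|)^{-2}.$$
We estimate $\cE(I_b(\cdot/R))$ by Proposition \ref{smoothed}, the contribution
of the first error term by \eqref{ball}, and that of the second by summing
\eqref{layer} over $s_0\in R^{-2}\Z$. Each of the three is
$O((R/t)^d(R^{-2}+t^{-2}))$. This proves \eqref{local}.

We now undo the magnification. Let $r>0$ and $R=rt$, and put
$F_\theta(x)=e^{-r\theta\cdot x}F(x)$. By the definition of $\cE$, and because
$\Prob(S\ne\bar S)\le L$,
\begin{equation}\label{undo}
\Rem(r\Omega,f(\cdot/r))=\cE(F_\theta(\cdot/R))+O(L).
\end{equation}
With $\theta=0$, \eqref{local} bounds this by $O((1+r)^dL)$. If $x_*\ne0$, we
can do better by taking $\theta=x_*/|x_*|$. We may assume that
$\theta\cdot x\ge|x_*|/2$ on the support of $f$. Then
$\|e^{-r\theta\cdot x}f\|_{C^m}\ls(1+r)^me^{-r|x_*|/2}$, and \eqref{local}
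bounds \eqref{undo} by $O(L)$, uniformly in $r$.

Suppose instead that $f$ has compact support in the interior of $\Omega$, and
take $\theta=0$. Then \eqref{undo} is again $O(L)$, uniformly in $r$. For
$R\le1$ this follows from \eqref{ball}. For $R\ge1$ it follows from
\eqref{low}, since the Fourier transform of $f(\cdot/R)$ has bounded $L^1$
norm.

Finally, we have assumed that $L$ is small. If $L$ is bounded below, the
remainder is $O(1+L^{1/2})=O(L)$ directly from \eqref{formula}. A partition of
unity now yields the following theorem.

\begin{Theorem}\label{main}
Let $\Omega\subset\R^d$ be a closed domain with smooth boundary, and let
$f\in C_c^\infty(\R^d)$. Suppose that at every point of $\partial\Omega$ in the
support of $f$, at least six principal curvatures are nonzero. Then there is a
constant $C$, depending only on $\Omega$ and $f$, such that for every $N$ and
all independent random vectors $X_1,\dots,X_N$ satisfying \eqref{walk},
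$$\Big|\,\E\,(f\one_\Omega)(S)-\int_\Omega f(x)\psi(x)\,dx\,\Big|
\le C\sum_{j=1}^N\E|X_j|^4 .$$
If $0\notin\partial\Omega$, one constant serves for all the dilates
$(r\Omega,f(\cdot/r))$, $r>0$. One constant also serves for any family of pairs
$(\Omega,f)$ that satisfy the hypothesis, have supports in a fixed ball, and
depend smoothly on a parameter in a compact set.
\end{Theorem}

The last assertion holds because nearby members of the family can use the same
charts, the same $c_0$, and the same bounds on derivatives.

\begin{Remark}
The hypothesis holds for convex bodies of positive curvature when $d\ge7$, and
for thin tubes around closed submanifolds of codimension at least seven. When
$d\ge10$ it holds for an open dense set of all compact smooth domains. This
follows from jet transversality, since the symmetric $n\times n$ matrices of
rank at most five then have codimension $(n-5)(n-4)/2>n$.
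\end{Remark}

\section{Formulas for norms, for lattice sums, and for likelihood ratios}
\label{sec:applications}

The function $\psi-\varphi$ is odd, so its integral over a centrally symmetric
domain vanishes. The statement about dilates in Theorem \ref{main} therefore
gives a Berry--Esseen theorem for norms.

\begin{Corollary}\label{norms}
Let $\|\cdot\|$ be a norm on $\R^d$ whose unit sphere is smooth and has at
least six nonzero principal curvatures everywhere. Then, under \eqref{walk},
$$\sup_{r>0}\Big|\,\Prob(\|S\|\le r)-\int_{\|x\|\le r}\varphi(x)\,dx\,\Big|
\le C\sum_j\E|X_j|^4,$$
where $C$ depends only on the norm.
\end{Corollary}

The simple random walk gives the curved counterpart of \eqref{polytope}.

\begin{Corollary}\label{lattice}
For $\Omega$ and $f$ as in Theorem \ref{main} and all real $t\ge1$,
$$\sum_{m\in t\Omega\cap\Z^d}f(m/t)=t^d\int_\Omega f(x)\,dx+O(t^{d-2}).$$
\end{Corollary}

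\begin{proof}
Let $N=2\lceil2t^2\rceil$, let $t_0=\sqrt N/2$, and let
$r=t/t_0\in[\frac12,1]$. Take the $X_j$ uniform on $\{\pm N^{-1/2}\}^d$. Then
$L=d^2/N$, $\psi=\varphi$, and $S\in t_0^{-1}\Z^d$. By Stirling's formula,
$$\Prob(S=m/t_0)=t_0^{-d}\varphi(m/t_0)\,(1+O(1/N))$$
for $m/t_0$ in a bounded set. Apply Theorem \ref{main} to the family
$(r\Omega,f(\cdot/r)/\varphi)$ and multiply by $t_0^d$.
\end{proof}

\begin{Remark}
For this walk, $N|S|^2$ is an integer, and it is at most $2dN$ with probability
at least $\frac12$. So the law of $|S|$ has an atom of mass $\gtrsim1/N$. The
order of the remainder in Corollary \ref{norms}, and hence in Theorem
\ref{main}, is therefore optimal.

Three nonzero curvatures are not enough. If they were, Corollary \ref{lattice}
would imply that a sphere of radius $\sqrt k$ about the origin contains $O(k)$
points of $\Z^4$. By Jacobi's theorem, for odd $k$ the number of points is
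eight times the sum of the divisors of $k$, which is not $O(k)$.
\end{Remark}

Finally, let $Y$ be a random vector with mean zero, identity covariance, and a
finite moment generating function near the origin. Put
$$\Theta(x)=\sup_{z\in\R^d}\big(z\cdot x-\log\E e^{z\cdot Y}\big),\qquad
W_N=2N\,\Theta\Big(\frac{Y_1+\dots+Y_N}N\Big),$$
where the $Y_j$ are independent copies of $Y$. Then $W_N$ is the likelihood
ratio statistic for testing the law of $Y$ within the exponential family that
it generates. After an affine change of coordinates, this includes the
multinomial test with $d+1$ cells. For that test, Ulyanov and Zubov \cite{UZ}
proved the chi-squared approximation with error $O(N^{-d/(d+1)})$.

\begin{Corollary}
Let $d\ge7$ and $w>0$. For every such $Y$, discrete or not,
$$\Prob(W_N\le w)=\Prob(\chi^2_d\le w)+O(1/N).$$
\end{Corollary}

\begin{proof}
The function $\Theta$ is convex. Near the origin it is smooth and equals
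$\frac12|x|^2+O(|x|^3)$. Hence, for small $|\varepsilon|$, the sets
$$\Omega_\varepsilon=\{x\mid2\varepsilon^{-2}\Theta(\varepsilon x)\le w\}$$
form a smooth family of convex bodies of positive curvature, where $\Omega_0$
is the ball of radius $\sqrt w$. Put
$\psi_\varepsilon=\varphi-\frac\varepsilon6\E(Y\cdot\nabla)^3\varphi$. By
Theorem \ref{main} with $\varepsilon=N^{-1/2}$,
$$\Prob(W_N\le w)=\int_{\Omega_\varepsilon}\psi_\varepsilon(x)\,dx+O(1/N).$$
Since $\Omega_{-\varepsilon}=-\Omega_\varepsilon$ and
$\psi_{-\varepsilon}(-x)=\psi_\varepsilon(x)$, the integral is a smooth even
function of $\varepsilon$. It therefore differs from its value at zero by
$O(\varepsilon^2)$.
\end{proof}

\end{document}
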